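\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title[Homoclinics for geodesic flows: a short proof]
{A short proof of the existence of homoclinics for geodesic flows of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Contreras and Oliveira that, for a
Kupka-Smale metric on a closed surface, each separatrix of each hyperbolic
closed geodesic contains a homoclinic orbit. The proof uses one Birkhoff
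section, of any genus, and applies to all Kupka-Smale Reeb flows on closed
3-manifolds.
\end{abstract}

\maketitle

\tableofcontents

\parskip +4pt

\section{Introduction.}

Consider a closed surface $M$, orientable or not, with a $C^\infty$ riemannian
metric, and let $\phi_t$ be its geodesic flow on the unit tangent bundle $SM$.
Call a closed orbit $\gamma$ {\it hyperbolic} when its two Floquet multipliers
lie off the unit circle. The orbits asymptotic to $\gamma$ in the future then
fill an immersed surface $W^s(\gamma)$, and those asymptotic to it in the past
fill another one, $W^u(\gamma)$. Deleting $\gamma$ from either surface leaves
one or two cylinders, the stable and unstable {\it separatrices} of $\gamma$.
An orbit is {\it homoclinic} to $\gamma$ when it lies in a separatrix of each
kind.

The metric, or its flow, is {\it Kupka-Smale} when
\begin{enumerate}[(i)]
\item no Floquet multiplier of a closed orbit is a root of unity;
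\item $W^u(\gamma)$ is transverse to $W^s(\gamma')$ for all hyperbolic closed
orbits $\gamma$, $\gamma'$, equal or not.
\end{enumerate}
Our aim is a short proof of

\begin{MainThm}[Contreras, Oliveira \cite{CO}]\label{TA}
Let $\gamma$ be a hyperbolic closed orbit of a Kupka-Smale geodesic flow of a
closed surface. Then every separatrix of $\gamma$ contains a homoclinic orbit,
and $\ov{W^s(\gamma)}=\ov{W^u(\gamma)}$.
\end{MainThm}

Results of this kind began with area preserving maps. Mather \cite{Ma1} showed
that the branches of a saddle generically have a common closure. He assumed
that elliptic points are Moser stable, a hypothesis later removed by Oliveira
and Contreras \cite{OC1}. Homoclinic points were found generically on the sphere
by Pixton \cite{Pi} and on the torus by Oliveira \cite{Ol}. Their arguments stop
at genus one, whereas the Birkhoff sections given by Contreras and Mazzucchelli
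\cite{CM} have unknown genus. For this reason the proof in \cite{CO} supplements
the Birkhoff section with a system of sections of genus at most one, built by
curve shortening and surgery. The return maps of this system are discontinuous,
and they are studied with the help of \cite{OC2} and \cite{OC1}.

Le Calvez and Sambarino \cite{LS} treated generic maps in every genus, using
fixed point indices on invariant domains. Colin, Hryniewicz and Rechtman
\cite{CHR} carried that method over to Reeb flows, and gave a second proof that
all the separatrices of a generic geodesic flow contain homoclinics. Besides (i)
and (ii), their proof uses a condition of Zehnder at elliptic orbits and the
generic density of closed geodesics, and it draws on the theory of Koropecki,
Le Calvez and Nassiri \cite{KLN}.

Here we need neither sections of low genus nor indices. The main observation is
proposition~\ref{rotation}: {\it a stable and an unstable branch with the same
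closure must intersect if some complementary domain of that closure has an
irrational prime end rotation number.} Otherwise we could form two loops $c$, $d$
such that the intersection numbers $c\cdot f^j d$ record the linking of chords
under an irrational rotation. This is impossible, because an iterate of the map
$f$ acts trivially on homology mod $2$. The second observation is that an
elliptic point may be replaced by a rigidly rotating disc. This makes it a
special case of the first observation, and it also removes elliptic points from
the proof of Mather's theorem. It follows that disjoint branches are dense, and
then an argument from \cite{LS} leaves room for only finitely many periodic
points.

A contact form $\lambda$ on a 3-manifold $N$ has a {\it Reeb vector field} $X$,
determined by $\lambda(X)=1$ and $d\lambda(X,\cdot)=0$. Geodesic flows are the
case of the Liouville form on $SM$. The definitions above apply to any smooth
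Reeb flow, and so does our proof.

\begin{MainThm}\label{TB}
Let $\gamma$ be a hyperbolic closed orbit of a Kupka-Smale Reeb flow on a closed
3-manifold. Then the separatrices of $\gamma$ have a common closure, and each
unstable separatrix of $\gamma$ meets each stable one.
\end{MainThm}

The statement on closures is in \cite[Thm.~B]{CO}. Homoclinics were obtained
there under assumptions on the sections, and in \cite[Thm.~1.4]{CHR} assuming
Zehnder's condition and the equidistribution of closed orbits.

Both theorems follow from one about surfaces. Let $f$ be an orientation
preserving homeomorphism of a closed connected oriented surface $S$. A point of
period $n$ is {\it elliptic} if, in some chart around it, $f^n$ is of class $C^1$
and its derivative at the point is an irrational rotation. A periodic point $p$
is a {\it saddle} if a disc around $p$ is cut into closed {\it sectors} by an even
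number of arcs issuing from $p$, and some iterate $f^n$ is given near $p$, in
suitable continuous coordinates on each sector, by
$$
A(x,y)=(2x,\,y/2),\qquad x,y\ge 0.
$$
The number of sectors need not be four. A {\it branch} of $p$ is the union of the
images under $f^{nj}$, $j\in\Z$, of a short initial piece of one of these arcs,
with $p$ removed. It is {\it unstable} if the arc is an $x$-axis and {\it stable}
if it is a $y$-axis. A branch is an injective continuous image of a line, on
which $f^n$ acts as a translation. We call $f$ {\it admissible} if
\begin{enumerate}
\item[(H1)] $f$ preserves a finite Borel measure $\mu$ which is positive on
non-empty open sets;
\item[(H2)] every periodic point is elliptic or a saddle;
\item[(H3)] some invariant open set $S_0$ contains all the branches and all but
finitely many saddles, and has a smooth structure for which $f|_{S_0}$ is a
diffeomorphism, the saddles in $S_0$ are hyperbolic, and the branches are smooth
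curves, the stable ones transverse to the unstable ones.
\end{enumerate}

\begin{MainThm}\label{TC}
Let $p$ be a saddle of an admissible homeomorphism $f$.
\begin{enumerate}
\item\label{C1} The branches of $p$ have a common closure.
\item\label{C2} If $f$ has an elliptic point, or infinitely many periodic points,
then each unstable branch of $p$ meets each stable branch of $p$.
\end{enumerate}
\end{MainThm}

Item~\eqref{C1} is a form of the theorems in \cite{Ma1} and \cite{OC1}, and
item~\eqref{C2} is a form of the main theorem of \cite{LS}. We prove both in
full. Apart from textbook dynamics, the proof of theorem~\ref{TA} quotes three
things. Two are also used in \cite{CO}: the existence of a Birkhoff section
(theorem~\ref{section}) and the topology of prime ends (\S\ref{ssprime}). The
third is the existence of infinitely many closed geodesics, which is elementary
unless $M$ is a sphere or a projective plane. No result of \cite{CO}, \cite{OC1},
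\cite{OC2}, \cite{LS} or \cite{KLN} is assumed.

Section~\ref{s2} contains the proof of theorem~\ref{TC}. Section~\ref{s3} turns a
Birkhoff section into an admissible homeomorphism, and section~\ref{s4} deduces
theorems~\ref{TA} and~\ref{TB}.

\section{Proof of Theorem C.}\label{s2}

Throughout this section $f$ is admissible. Its non-zero iterates are admissible
too, with the same saddles and branches, because every non-zero power of $A$ is
topologically conjugate to $A$. By (H2) the fixed points of each iterate are
isolated, hence finite in number. Thus there are countably many periodic points.
By transversality there are also countably many points where a stable branch
meets an unstable one. A {\it continuum} is a compact connected set with more than
one point. By (H1), each component of the complement of an invariant continuum is
periodic.

\subsection{Blowing up an elliptic orbit.}\label{ssblow}\quad

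Let $o$ be an elliptic point of period $n$ and let $O$ be its orbit. Take a chart
at $o$ as in the definition, and transport it to $f^i(o)$ by $f^i$ for $0<i<n$.
Replace each point of $O$ by its circle of directions in these charts, and fill
each circle with a unit disc. We get a closed surface $S'$ and a map
$\pi:S'\to S$ which collapses the discs. The map $f|_{S\setminus O}$ extends to a
homeomorphism $f'$ of $S'$ which permutes the discs isometrically and whose
$n$-th iterate is the irrational rotation $df^n(o)$ on each of them.

The map $f'$ is admissible. Indeed, we can use $\mu|_{S\setminus O}$ plus Lebesgue
measure on the discs in (H1), and $S_0\setminus O$ in (H3). The only periodic
points in the closed discs are their centres, which are elliptic. The saddles and
branches are those of $f$, and {\it the closure of a branch in $S'$ misses the
open discs}. By compactness $\pi$ maps it onto the closure of the branch in $S$.

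\subsection{Prime ends.}\label{ssprime}\quad

Let $K\subset S$ be a continuum and let $U$ be a component of $S\setminus K$. An
{\it end-cut} is a path $[0,1[\,\to U$ which converges in $S$ to a point of $K$. A
{\it cross-cut} is an open simple arc in $U$ whose two halves are end-cuts. We use
the following facts from Carath\'eodory's theory, none of which involves dynamics.
They are proved for surfaces in \cite{Ma1}, \cite{Ma2}, and reviewed in
\cite[\S 3]{KLN} and \cite[\S 2]{OC1}.

\begin{enumerate}
\item[(P1)] $U$ is the interior of a compact surface $\wh U$ with non-empty
boundary. The points of $\partial\wh U$ are the {\it prime ends}. A homeomorphism
of $S$ which preserves $U$ induces a homeomorphism of $\wh U$. If $U$ is the
interior of an embedded closed disc, then $\wh U$ is that disc.

\item[(P2)] Each prime end $e$ has a {\it chain} $(V_n,\sigma_n)$. This means that
$V_1\supset V_2\supset\cdots$ are the traces on $U$ of a basis of half-disc
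neighborhoods of $e$, that the frontier of $V_n$ in $U$ is a cross-cut $\sigma_n$,
and that the $\sigma_n$ have disjoint closures in $S$ and shrink to a point of
$K$. The points so obtained from all the chains of $e$ are its {\it principal
points}. They form a connected set. If there is only one, then some end-cut
converges to it in $S$ and to $e$ in $\wh U$.

\item[(P3)] Every end-cut converges in $\wh U$ to a prime end. End-cuts with
different limits in $S$ have different limits in $\wh U$.
\end{enumerate}

\begin{Lemma}\label{many}
Let $C$ be a component of $\partial\wh U$ and let $Z\subset S$ be countable. Then
some end-cut converges in $\wh U$ to a point of $C$, and in $S$ to a point outside
$Z$.
\end{Lemma}

\begin{proof}
Take a chain $(V_n,\sigma_n)$ of a point of $C$. Let $D\subset S$ be an open disc
around an endpoint of $\sigma_2$, disjoint from $\sigma_1$. It meets $V_1$, and
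$D\cap K$ is uncountable. Since $D\setminus Z$ is path connected, it contains a
path from $V_1$ to $K$. This path stays in $V_1$ until it first reaches $K$,
because it does not cross $\sigma_1$. Its initial part is the required end-cut.
\end{proof}

\subsection{The closure of the branches.} Proof of item~\eqref{C1}.

The next two lemmas are essentially due to Mather \cite{Ma1}, and step~1 below is
the argument of Cartwright and Littlewood \cite{CL}. Thanks to \S\ref{ssblow}, we
never have to analyse a prime end at an elliptic point.

\begin{Lemma}\label{accum}
A branch which meets an invariant continuum $K$ is contained in $K$.
\end{Lemma}

\begin{proof}
Let $L$ be a branch of $p$ which meets $K$. Replacing $f$ by a positive or negative
iterate, assume that $L$ is invariant and stable. Then $p\in K$. Suppose that
$L\not\subset K$. Since $L\cap K$ is invariant under the translation $f|_L$, some
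subarc $\tau$ of $L$ is a cross-cut of a component $U$ of $S\setminus K$. After a
further iteration $fU=U$. The cross-cuts $f^n\tau$ shrink to $p$. Along a
subsequence, points $z_n\in f^n\tau$ converge in $\wh U$ to a prime end. Let
$(V_j,\sigma_j)$ be a chain of it.

Fix $j$. For large $n$ in the subsequence, $f^n\tau$ meets $V_{j+1}$ and is too
small to meet both $\sigma_{j+1}$ and $\sigma_j$. So it lies in the half-disc $V_j$,
and it divides $U$ into two open sets, one of which is contained in $V_j$. The
measures of these two sets are positive and independent of $n$. This is impossible,
since $\mu(V_j)\to 0$.
\end{proof}

\begin{Lemma}\label{nofixed}
Let $K$ be an invariant continuum which contains no elliptic fixed point, and let
$U$ be an invariant component of $S\setminus K$. Then $f$ fixes no prime end of $U$.
\end{Lemma}

\begin{proof}
Suppose that $e$ is a fixed prime end, with a chain $(V_n,\sigma_n)$.

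{\it Step 1. Some end-cut $\ell$ converges to $e$ in $\wh U$ and to a saddle $p$
in $S$.}

For large $n$, both $V_n$ and $fV_n$ are half-discs around $e$ inside $V_2$. If
$\sigma_n$ and $f\sigma_n$ were disjoint, one of these half-discs would contain the
other together with its cross-cut, and would have larger measure. Hence
$\sigma_n\cap f\sigma_n\neq\emptyset$, and the limit of the $\sigma_n$ is a fixed
point. So the principal points of $e$ form a connected subset of the finite set of
fixed points in $K$. Now apply (P2).

{\it Step 2. The sets $V_n$ shrink to $p$ in $S$.}

In this step we replace $f$ by an iterate which is given by $A$ on each sector of
$p$. Say that a sector is {\it occupied} if points of $K$ in its interior accumulate
on $p$. The orbits of these points then accumulate on both branches bounding the
sector, so these branches lie in $K$ by lemma~\ref{accum}.

We claim that no tail of $\ell$ lies in an occupied sector. Suppose one does. After
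shortening $\ell$, both $\ell$ and $f\ell$ lie in a square $Q=\,]0,\varepsilon[^2$ of
that sector on which $f=A$. Both converge to $e$, so both cross $\sigma_n$ for large
$n$. Starting at a point $a_n\in\ell\cap\sigma_n$, follow $\sigma_n$ and then $f\ell$
to get a path $\kappa_n$ in $U$ from $a_n$ to $f(a_n)$. These paths shrink to $p$ and
cannot cross the sides of the sector, so they lie in $Q$ for large $n$. Write
$H(x,y)=xy$. Choose first a large $n$, then $w\in K\cap Q$, and then $m$, such that
$$
\min_{\kappa_n}H\;>\;H(w)\;>\;\max_{\kappa_m}H .
$$
Let $\delta$ be the part of $\ell$ from $a_n$ to $a_m$. The loop
$$
c=\delta+\kappa_m-A\delta-\kappa_n
$$
lies in $U\cap Q$ and bounds a 2-chain in $Q$. Project this 2-chain to the cylinder
$]0,\infty[^2/A$. There its boundary is $\kappa_m-\kappa_n$, the difference of two
loops which go once around the cylinder, on opposite sides of the circle $H=H(w)$. So
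it covers the image of $w$ with degree $\pm1$. Therefore $c$ has non-zero winding
number around some point $A^jw\in Q$. The orbit segment between $w$ and $A^jw$ stays
in $Q$, hence $A^jw=f^j(w)\in K$. But the winding number of $c$, extended by zero
outside $Q$, is locally constant on $S\setminus c$ and vanishes at $p$. So it vanishes
on the connected set $K$. This contradiction proves the claim.

Since $p$ is not isolated in $K$, at least one branch of $p$ lies in $K$. Cut a small
disc around $p$ along the initial arcs of all such branches. A tail of $\ell$ lies in
one of the resulting open wedges. By the claim and lemma~\ref{accum}, this wedge is
made of unoccupied sectors and of arcs of branches disjoint from $K$. Thus near $p$
the wedge lies in $U$, while its two sides lie in $K$. An arc $\tau$ across the wedge,
close to $p$, is then a cross-cut which cuts off from $U$ an arbitrarily small piece
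containing a tail of $\ell$. The endpoints of $\tau$ are not $p$, so by (P3) its
closure in $\wh U$ misses $e$. For large $n$ the connected set $V_n$ is therefore
disjoint from $\tau$, and lies in that small piece.

{\it Step 3. Conclusion.}

Let $C$ be the circle of $\partial\wh U$ through $e$. On $C$ the map $f$ preserves
orientation and has a fixed point. So every orbit in $C$ tends to a fixed prime end in
each direction of time. Let an end-cut converge in $\wh U$ to a point of $C$, and in
$S$ to $z$. By step~2, which applies to every fixed prime end, the orbit of $z$ tends
to a saddle in each direction of time. Hence $z$ is a saddle, or it lies on a stable
and on an unstable branch. There are only countably many such points, and this
contradicts lemma~\ref{many}.
\end{proof}

\begin{proof}[\bf Proof of item~\eqref{C1} of theorem~\ref{TC}]
Pass to an iterate which preserves each branch of $p$, and blow up its finitely many
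elliptic fixed points. By \S\ref{ssblow} it suffices to treat the new map. Let $L$,
$L'$ be branches of $p$. The invariant continuum $K=\ov L$ now contains no elliptic
fixed point. If $L'\not\subset K$, then by lemma~\ref{accum} the branch $L'$ lies in a
component $U$ of $S\setminus K$, which is invariant. Followed towards $p$, it is an
end-cut of $U$ whose prime end is fixed. This contradicts lemma~\ref{nofixed}. So
$L'\subset\ov L$, and by symmetry the two closures agree.
\end{proof}

\subsection{Disjoint branches are dense.}\quad

Let $L$ be an invariant branch, and let $D$ be a closed disc which meets $L$ and
contains no fixed point. Write $L[D]$ for the initial segment of $L$, from its saddle
(excluded) to its first point in $D$ (included). Then $f(L[D])=L[fD]$. We borrow the
following remark from Le Calvez and Sambarino \cite[\S 5]{LS}. For all $j\ge1$,
\begin{equation}\label{first}
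\begin{aligned}
L[D]\cap f^{j}D&=\emptyset &&\text{ if $L$ is unstable,}\\
L[D]\cap f^{-j}D&=\emptyset &&\text{ if $L$ is stable.}
\end{aligned}
\end{equation}
Indeed, in the unstable case $f^{-j}(L[D])$ is a strictly shorter initial segment of
$L$, so it misses $D$. The stable case is symmetric.

From now on intersection numbers are taken mod $2$. The next proposition is the heart
of the proof. Prime end rotation is also played against finite genus in
\cite[\S 4]{KLN}, where the aim is to keep translation arcs off the frontier of an
invariant domain.

\begin{Proposition}\label{rotation}
Let $L^u$ and $L^s$ be an unstable and a stable branch which are disjoint and have the
same closure $K$. Then every component $U$ of $S\setminus K$ has a periodic prime end.
\end{Proposition}

\begin{proof}
Let $C$ be a circle of $\partial\wh U$. Pass to an iterate which preserves $L^u$,
$L^s$, $U$ and $C$, and which acts trivially on the finite group $H_1(S;\Z/2)$. Suppose
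that $C$ contains no periodic point. Then its orbits are cyclically ordered like those
of a rotation of $\R/\Z$ by an irrational number $\rho$.

By lemma~\ref{many} there is an end-cut $\ell$ which converges to some $e\in C$ and to
a non-periodic point $x\in K$. Let $\xi$ be an open path in $U$, inside a collar of
$C$, which begins with a tail of $\ell$ reversed and ends with a tail of $f\ell$. It
joins $e$ to $fe$ in $\wh U$, and $x$ to $fx$ in $S$. For $j\ge2$ the paths $\xi$ and
$f^j\xi$ have four distinct endpoints, both in $S$ and in $\wh U$. So they meet in a
compact subset of $U$, and their intersection number is defined. Both are homotopic in
$\wh U$, with fixed endpoints, to paths in $C$. Hence this number is $1$ exactly when
the pairs $\{e,fe\}$ and $\{f^je,f^{j+1}e\}$ are linked on $C$. Writing $\|\cdot\|$ for
the distance to the nearest integer, we get
$$
\xi\cdot f^j\xi=1\quad\Longleftrightarrow\quad\|j\rho\|<\|\rho\|.
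$$
Since $0<\|\rho\|<\frac12$ and the multiples of $\rho$ are dense in $\R/\Z$, there is
$J$ such that
\begin{equation}\label{both}
\xi\cdot f^j\xi\ \text{ takes both values $0$ and $1$ for }\ 2\le j\le J.
\end{equation}

Let $D$ be a closed disc with $x$ in its interior, and put $D_i=f^iD$. The points $f^ix$
are distinct and lie outside $U$. So we can take $D$ so small that $D_0,\dots,D_{J+1}$
are pairwise disjoint and
$$
(D_0\cup D_1)\cap f^j\xi=\emptyset=(D_j\cup D_{j+1})\cap\xi
\qquad\text{for }2\le j\le J.
$$
Both branches meet $D$, because $x\in K$. Each of the arcs $L^u[D_1]\supset L^u[D_0]$
and $L^s[D_0]\supset L^s[D_1]$ meets both $D_0$ and $D_1$. So we can close $\xi$ to a
loop $c$ by a path in $D_0\cup D_1\cup L^u[D_1]$, and to a loop $d$ by a path in
$D_0\cup D_1\cup L^s[D_0]$. Then
$$
c\subset\xi\cup D_0\cup D_1\cup L^u[D_1],\qquad
f^jd\subset f^j\xi\cup D_j\cup D_{j+1}\cup L^s[D_j].
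$$
Let $2\le j\le J$. By \eqref{first}, $L^u[D_1]$ misses $D_j\cup D_{j+1}$ and $L^s[D_j]$
misses $D_0\cup D_1$. The two branches miss each other, and they miss the paths $\xi$
and $f^j\xi$, which lie in $U$. With our choice of $D$, it follows that $c$ and $f^jd$
meet only where $\xi$ meets $f^j\xi$. Therefore
$$
\xi\cdot f^j\xi=[c]\cdot f^j_*[d]=[c]\cdot[d]\qquad\text{for }2\le j\le J,
$$
which contradicts \eqref{both}.
\end{proof}

\begin{Corollary}\label{dense}
If an unstable branch $L^u$ and a stable branch $L^s$ of a saddle $p$ are disjoint, then
every branch of $p$ is dense in $S$, and $f$ has no elliptic points.
\end{Corollary}

\begin{proof}
Let $K$ be the common closure of the branches of $p$. Suppose that it contains an elliptic
point $o$, and blow up the orbit of $o$. By item~\eqref{C1}, applied to $f'$, the branches
$L^u$ and $L^s$ have the same closure $K'$ in $S'$. This set misses the open disc $U$
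inserted at $o$. It meets the circle $\partial U$, because $\pi(K')=K$. Some iterate of
$f'$ preserves $K'$ and rotates $\partial U$ irrationally, so $\partial U\subset K'$. Thus
$U$ is a component of $S'\setminus K'$. Its circle of prime ends is $\partial U$, which has
no periodic point. This contradicts proposition~\ref{rotation}.

So $K$ contains no elliptic point of any period. By lemma~\ref{nofixed}, applied to the
iterates of $f$, a component of $S\setminus K$ has no periodic prime end. By
proposition~\ref{rotation} it has one. Hence $K=S$.
\end{proof}

\subsection{Homoclinics in any genus.} Proof of item~\eqref{C2}.

Suppose that an unstable branch $L^u$ and a stable branch $L^s$ of $p$ are disjoint. By
corollary~\ref{dense} both are dense, and all periodic points are saddles. We must show
that there are finitely many. By (H3) it is enough to bound the number $n$ of distinct
saddles $q_1,\dots,q_n$ in $S_0\setminus\{p\}$. Pass to an iterate which preserves each
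branch of $p,q_1,\dots,q_n$.

First, no $q_i$ has a homoclinic point. Such a point would be transverse, and by the
$\lambda$-lemma $W^s(q_i)\cup W^u(q_i)$ would contain the boundary of a small rectangle.
The dense curves $L^u$ and $L^s$ would both meet this boundary. Since $q_i\ne p$, this
means that $L^u$ meets $W^s(q_i)$ and $L^s$ meets $W^u(q_i)$. These intersections are
transverse, so the $\lambda$-lemma at $q_i$ gives $L^u\cap L^s\ne\emptyset$, contrary to
our assumption.

By corollary~\ref{dense}, all the branches of all the $q_i$ are therefore dense. We finish
with the argument of \cite[Prop.~5.1]{LS}. Write $q_i\to q_j$ when an unstable branch of
$q_i$ meets a stable branch of $q_j$. This relation is transitive by the $\lambda$-lemma,
and we have just seen that it is irreflexive. So we can number the saddles in such a way
that $q_i\to q_j$ implies $i<j$.

Take a closed disc $D$ with $D\cap fD=\emptyset$. Let $\alpha_i$ be the loop formed by
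$q_i$, the arcs $L[D]$ of its two unstable branches, and a path in $D$. Let $\beta_i$ be the
loop formed by $q_i$, the arcs $L[fD]$ of its two stable branches, and a path in $fD$. By
\eqref{first},
$$
\alpha_i\cap\beta_j\subset W^u(q_i)\cap W^s(q_j).
$$
So $\alpha_i$ and $\beta_j$ are disjoint for $i>j$, while $\alpha_i$ and $\beta_i$ meet only
at $q_i$, where they cross. The matrix $(\alpha_i\cdot\beta_j)$ is triangular with ones on the
diagonal. Hence $n\le\dim H_1(S;\Z/2)$.
\qed

\section{Closing up the return map.}\label{s3}

Let $\phi_t$ be a Kupka-Smale Reeb flow, with vector field $X$, on a closed connected contact
3-manifold $(N,\lambda)$. Our starting point is the following theorem.\footnote{The recent
preprint \cite{Ev}, whose text we have not been able to consult, announces Birkhoff sections
for all Reeb flows. We do not use it.}

\begin{Theorem}[Contreras, Mazzucchelli {\cite[Thm.~A]{CM}}]\label{section}
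The flow has a Birkhoff section. That is, there is a compact connected immersed surface
$\Sigma$ whose boundary covers a finite union $B$ of closed orbits, whose interior is embedded
in $N\setminus B$ and transverse to $X$, and which meets every orbit segment of some fixed
duration $T_0$.
\end{Theorem}

In this section we deduce

\begin{Proposition}\label{model}
There is an admissible homeomorphism $f:S\to S$ such that:
\begin{enumerate}[(a)]
\item The set $S_0$ in {\rm(H3)} is a surface embedded in $N\setminus B$, transverse to $X$ and
meeting every orbit outside $B$, and $f|_{S_0}$ is its first return map.
\item For each hyperbolic closed orbit $\gamma$ there is a saddle $p$ of $f$ such that the stable
(unstable) separatrices of $\gamma$ are the sets $\phi_\R(L)$, where $L$ runs over the stable
(unstable) branches of $p$.
\end{enumerate}
\end{Proposition}

The tools are standard. The averaging in \S\ref{ssav} goes back to Schwartzman \cite{Sc} and
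Fried \cite{Fri}, and boundary circles are collapsed to points in \cite{CHR} as well.

\subsection{A section transverse up to the boundary.}\label{ssav}\quad

Replace each orbit in $B$ by its torus of normal directions. This gives a compact manifold
$\wh N$ with interior $N\setminus B$. The flow extends smoothly to $\wh N$, and on the boundary
tori it is induced by the linearized flow. Since $\Sigma$ is immersed up to its boundary, it
lifts to a smooth map $\Sigma\to\wh N$.

The integer intersection number with $\Sigma$ defines a class in
$H^1(N\setminus B;\Z)=H^1(\wh N;\Z)$. Represent it by a smooth closed 1-form $\eta$ on $\wh N$.
An orbit segment from the interior of $\Sigma$ to its $n$-th return can be closed by a path in
the interior of $\Sigma$ whose length in $\wh N$ is uniformly bounded. The resulting loop has
intersection number $n$ with $\Sigma$, so the integral of $\eta$ over the segment is $n+O(1)$.
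Return times are at most $T_0$, hence there is a constant $b$ with
$$
\int_0^T\eta(X)(\phi_tz)\,dt\;\ge\;T/T_0-b
$$
for all $T>0$ and $z\in N\setminus B$. By continuity this holds for all $z\in\wh N$. For large
$T$ the closed form $\frac1T\int_0^T\phi_t^*\eta\,dt$ is therefore positive on $X$ everywhere.
It has integer periods, so it is the differential of a fibration $\wh N\to\R/\Z$ which increases
along the orbits.

Let $F$ be a component of a fibre. It is a compact surface with $\partial F=F\cap\partial\wh N$,
transverse to the flow at all its points. As $\wh N$ is connected, $F$ meets every orbit. For the
same reason each circle of $\partial F$ meets every orbit of the torus which contains it. The
first return map $g$ is a diffeomorphism of $F$. It preserves $d\lambda$, which is an area form of
finite total area on the interior $S_0$ of $F$. By (i) and the Hartman-Grobman theorem, each
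periodic point in $S_0$ is elliptic or a hyperbolic saddle. For $\gamma\not\subset B$, any point
$p\in\gamma\cap S_0$ satisfies (b).

\subsection{Elliptic boundary orbits.}\quad

If an orbit in $B$ is not hyperbolic, then by (i) its torus contains no closed orbit. So the first
return map to a circle of $\partial F$ in this torus is a smooth diffeomorphism without periodic
points. By Denjoy's theorem it is topologically conjugate to an irrational rotation. Use the
conjugacy to fill these circles with unit discs, and extend $g$ and the measure to the discs as in
\S\ref{ssblow}. The only new periodic points are the centres, and they are elliptic.

\subsection{Hyperbolic boundary orbits.}\quad

Let $\gamma\subset B$ be hyperbolic. Collapse to a point each circle of $\partial F$ in the torus
of $\gamma$. We check that the point $p$ obtained from such a circle $C$ is a saddle.

Let $\Delta\subset N$ be a small disc transverse to $\gamma$, let $P$ be its Poincar\'e map, and
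let $\wh\Delta$ be its lift to $\wh N$. The circle $C_\Delta=\wh\Delta\cap\partial\wh N$ is a global
section of the flow on the torus. The stable and unstable directions cut it into four quarters, and
their orbits are the only closed orbits on the torus. These closed orbits cut $C$ into finitely many
closed arcs. Choose $n>0$ such that $g^n$ preserves each arc.

Let $I$ be one of the arcs. Since $I$ is simply connected, we can slide it along the flow into
$C_\Delta$ by a smoothly varying time. The resulting map $h:I\to C_\Delta$ is an immersion which sends
the endpoints of $I$, and no other points, to stable or unstable directions. So $h$ is a
diffeomorphism onto a quarter. By the implicit function theorem it extends, still along the flow, to a
diffeomorphism from a neighborhood of $I$ in $F$ onto a neighborhood of this quarter in $\wh\Delta$.

The map $hg^nh^{-1}$ moves points of $\wh\Delta$ along their orbits, by a continuous time, back to
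$\wh\Delta$. On the quarter this time is a constant multiple $j$ of the period of $\gamma$. Here $j>0$,
as we see at an endpoint of $I$, which $g^n$ fixes. Thus $hg^nh^{-1}=P^j$ near the quarter. The quarter
corresponds to a closed quadrant of $\Delta$ between a local stable and a local unstable branch. By the
Hartman-Grobman theorem, $P^j$ is topologically conjugate to $A$ near the vertex of this quadrant.

The preimages of these quadrants, one for each arc $I$, fill a neighborhood of $C$ in $F$. They are
separated by the arcs in which the local separatrices of $\gamma$ cut $F$, alternately stable and
unstable. After the collapse they are the sectors of a saddle $p$. The circle $C$ meets every closed
orbit on the torus, so each separatrix contains one of these arcs. Every orbit of the separatrix crosses
that arc as it approaches $\gamma$. This gives (b).

We have obtained a closed connected oriented surface $S\supset S_0$ and a homeomorphism $f$ which
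satisfies (H1) and (H2). All its branches lie in $S_0$, where they are cut out by separatrices. So (H3)
follows from (ii), and proposition~\ref{model} is proved.
\qed

\section{Application to geodesic flows and Reeb flows.}\label{s4}

\begin{Proposition}\label{infinite}
The conclusions of theorem~\ref{TB} hold for every Kupka-Smale Reeb flow on a closed connected
3-manifold which has infinitely many closed orbits.
\end{Proposition}

\begin{proof}
Take $f$ and $p$ from proposition~\ref{model}. If $L$ and $L'$ are branches of $p$, then
$L\subset\ov{L'}$ by item~\eqref{C1} of theorem~\ref{TC}. Both lie in $S_0$, so the inclusion also holds
in $N$, and therefore $\phi_\R(L)\subset\ov{\phi_\R(L')}$. By (b), the separatrices of $\gamma$ have a
common closure. By (a), $f$ has infinitely many periodic points. So item~\eqref{C2} of theorem~\ref{TC}
shows that each unstable separatrix of $\gamma$ meets each stable one.
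\end{proof}

\begin{proof}[\bf Proof of theorem~\ref{TA}]
We may assume that $M$ is connected. It has infinitely many closed geodesics. To see this we may pass to
the orientable double cover. In positive genus, minimize length in a free homotopy class representing each
primitive homology class. On the sphere, every metric has infinitely many closed geodesics by Bangert
\cite{Ba} and Franks \cite{Fra}.

Thus proposition~\ref{infinite} applies, and every separatrix of $\gamma$ contains a homoclinic orbit. The
common closure of the separatrices contains $\gamma$, so it equals both $\ov{W^s(\gamma)}$ and
$\ov{W^u(\gamma)}$.
\end{proof}

\begin{proof}[\bf Proof of theorem~\ref{TB}]
We may assume that the manifold is connected. A Reeb flow satisfying (i) has two or infinitely many closed
orbits \cite[Thm.~1.2]{CDR}. If it has exactly two, neither is hyperbolic \cite{CGHHL}. As $\gamma$ is
hyperbolic, proposition~\ref{infinite} applies.
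\end{proof}

\end{document}
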